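# The global Gross–Prasad conjecture for SO(n+1) × SO(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global Gross–Prasad conjecture for tempered cuspidal representations of $SO(n+1)\times SO(n)$, in every rank and over every number field. The new implication is that a nonzero central $L$-value forces a nonzero period. The proof applies automorphic descent twice to a residual Eisenstein series. It detects the local obstruction through a limit of Plancherel integrals.

## 1. Introduction

Let $F$ be a number field with adeles $\mathbb A$. Take two quadratic spaces over $F$, one a nondegenerate hyperplane in the other. Write $V_0$ for the one of odd dimension and $W$ for the one of even dimension $k$. We assume $k\ge4$, since the case $k=2$ is due to Waldspurger. Let $H_0$ be the special orthogonal group of the smaller space.

Let $\pi_0$ and $\sigma$ be irreducible spaces of cusp forms on $SO(V_0)$ and $SO(W)$, tempered at every place. The Gross–Prasad period is
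$$\mathcal P(\varphi,\phi)=\int_{H_0(F)\backslash H_0(\mathbb A)}\varphi(h)\overline{\phi(h)}\,dh,\qquad \varphi\in\sigma,\ \phi\in\pi_0 .$$

**Theorem 1.** *The following are equivalent.*

*(a) $\mathcal P$ is nonzero on $\sigma'\times\pi_0$ for some space of cusp forms $\sigma'\simeq\sigma$.*

*(b) $L(\frac12,\pi_0\times\sigma)\ne0$, and for every place $v$ there is a nonzero $H_0(F_v)$-invariant sesquilinear form on $\sigma_v\times\pi_{0,v}$.*

*Consequently, for a pair of everywhere tempered discrete global parameters, the central value is nonzero if and only if some member of the global Vogan packet has a nonzero period.*

This is the conjecture of Gross and Prasad [GP]; see also [GGP, §§24, 26]. The space $\sigma'$ appears because $\sigma$ can have multiplicity two, a point made by Xue [X].

We can say exactly which copies of $\sigma$ carry the period. Let $\theta$ be a rational isometric involution of the larger space that induces a reflection of $W$ and an element of $SO(V_0)$. It acts on automorphic forms by conjugation, and it preserves $\pi_0$ and $\mathcal P$. If (b) holds and $\theta\sigma=\sigma$, then $\theta$ acts by a sign $\varsigma$ on the line of $H_0(\mathbb A)$-invariant forms on $\sigma\times\pi_0$. If $\varsigma=-1$, the period obviously vanishes.

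**Theorem 2.** *Assume (b). If $\theta\sigma\neq\sigma$, or if $\theta\sigma=\sigma$ and $\varsigma=1$, then $\mathcal P\neq0$ on $\sigma\times\pi_0$.*

**Previous results.** Jiang and Zhang [JZ2] proved (a)⇒(b), after work of Ginzburg, Jiang and Rallis [GJR]. They obtained the converse only under an unproved hypothesis on Fourier coefficients of residual representations. The converse was known for $SO(3)\times SO(2)$ [W1], for $SO(4)\times SO(3)$ [HK, Ic], and for endoscopic representations of $SO(5)\times SO(4)$ [GI].

For unitary groups the conjecture and its refinement were proved with the Jacquet–Rallis trace formula [Z, BP, BLZZ, BCZ]. Mao and Wan [MWa] recently proposed an orthogonal analogue of that trace formula and proved its fundamental lemma. They list smooth transfer and the geometric and spectral comparisons as open.

The new result here is (b)⇒(a) in all ranks, with no local restriction beyond temperedness. We do not prove the Ichino–Ikeda formula [II] for $|\mathcal P|^2$.

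**Method.** Let $\Pi$ and $\Sigma$ be the parameters. Jiang and Zhang work with the residual representation of parameter $\Pi[2]\boxplus\Sigma$. We use a larger one and descend twice:
$$\Pi[2]\boxplus\Sigma[3]\ \longrightarrow\ \Pi\boxplus\Sigma[2]\ \longrightarrow\ \Sigma .$$
The composite can be computed by the root exchanges of Ginzburg, Rallis and Soudry [GRS]. Its asymptotics are governed by a local integral like the explicit descent of Lapid and Mao [LM]. We show that this integral is nonzero by a spectral limit modelled on that of Beuzart-Plessis [BP, §3]. An argument with poles of Eisenstein series then shows that the middle representation has a component induced from $\Sigma|\det|^{1/2}\otimes\pi_0$ whose second descent is nonzero. That descent is a multiple of the period.

## 2. Conventions and results used

Write $[R]=R(F)\backslash R(\mathbb A)$, $\tau^s=\tau|\det|^s$ and $\tau[a]=\tau^{(a-1)/2}\boxplus\dots\boxplus\tau^{(1-a)/2}$. The symbols $\times$ and $\rtimes$ denote normalized induction. Archimedean representations are Casselman–Wallach unless stated otherwise. Fix a nontrivial character $\psi$ of $F\backslash\mathbb A$.

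**(A) Classification** ([Ar], completed by [AGIKMS, HD]; for inner forms [Is, CZ, Sh]). A cuspidal representation of an odd special orthogonal group has a parameter $\boxplus\,\tau_i[a_i]$ with self-dual cuspidal $\tau_i$. The parameter determines the infinitesimal character. It also gives the Satake parameter at every unramified place outside a finite set depending only on the group.

For generic parameters (all $a_i=1$), the local components lie in the corresponding $L$-packets and Arthur's multiplicity formula holds, with multiplicity one. The same is true for full even orthogonal groups. Thus $\pi_0$ and $\sigma$ have parameters $\Pi_0=\boxplus\,\Pi_i$ and $\Sigma=\boxplus\,\Sigma_j$ with distinct tempered summands. The functions $L(s,\Pi_i,\wedge^2)$ and $L(s,\Sigma_j,\mathrm{Sym}^2)$ have poles at $s=1$.

We use two local consequences. On a family induced from discrete series of a Levi subgroup $M$, the Plancherel density is a positive multiple of $|\gamma(0,\cdot,\hat{\mathfrak g}/\hat{\mathfrak m},\psi)|$. The real exponents of the cuspidal support, or infinitesimal character, of a tempered representation lie in $\frac12\mathbb Z$.

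**(B) Local Gross–Prasad theory** [AGRS, SZ, W2, MW3, Lu, II]. Invariant forms are unique up to scalars. A tempered Vogan packet has exactly one distinguished pair, described at finite places by root numbers. The integral of a product of tempered matrix coefficients over the smaller group converges, even when multiplied by a small power of $\|h\|$. It is positive semidefinite, and it is nonzero exactly for distinguished pairs. For unramified data it is nonzero on spherical vectors.

**(C) Zeta integrals** [GPSR, JZ1, JZ2]. Let $\rho,\rho'$ be cuspidal representations of special orthogonal groups whose dimensions differ by one, and let $\tau$ be generic isobaric. The Bessel period against $\rho'$ of an Eisenstein series induced from $\tau^s\otimes\rho$ unfolds to an integral of Gross–Prasad periods of $(\rho,\rho')$. In particular it vanishes if they do. The case we need explicitly is (5.2). The implication (a)⇒(b) holds for all generic parameters.

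**(D) Eisenstein series.** Automorphic forms decompose according to cuspidal support. Each summand is spanned by Laurent coefficients of Eisenstein series with that support [FS]. For a maximal parabolic subgroup and cuspidal data, the poles of the global intertwining operator in $\mathrm{Re}\,s>0$ are simple [MW2, IV.3.11].

**(E) General linear groups** [MW1]. For tempered $\tau,\tau'$, the standard intertwining operator on $\tau^s\times\tau'$ is $L(s,\tau\times\tau'^\vee)$ times an operator that is holomorphic and invertible for $|\mathrm{Re}\,s|<1$.

**Fourier coefficients.** Let $a\wedge b$ be the skew map $x\mapsto(x,b)a-(x,a)b$. A *chain* $\mathbf x=(x_1,\dots,x_j)$ is a basis of a totally isotropic subspace $X$. Let $N_{\mathbf x}$ be the unipotent radical of the stabilizer of its flag. For $z\in X^\perp/X$, put $x_{j+1}=z$ and define a character of $N_{\mathbf x}$ by
$$\exp(x_i\wedge a)\mapsto\psi((x_{i+1},a)),\qquad a\perp x_1,\dots,x_i .$$
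Let $f^{\mathbf x;z}$ be the corresponding Fourier coefficient of an automorphic function $f$. For anisotropic $z$ it is a *Bessel coefficient of depth $j$*. For isotropic $z\neq0$, Fourier expansion along $N_{\mathbf x,z}/N_{\mathbf x}$ gives
$$f^{\mathbf x;z}=\sum_{z'}f^{\mathbf x,z;z'}.\tag{2.1}$$

At each place define $b_i(g)$ by $b_1\cdots b_i=\|g^{-1}(x_1\wedge\dots\wedge x_i)\|$, where the wedge is the exterior product. A function $\mathcal W$ of uniform moderate growth that transforms by the character with $z=0$ satisfies the usual Whittaker estimate
$$|\mathcal W(g)|\ll_L\|g\|^B\prod_{i<j}\bigl(1+b_{i+1}(g)/b_i(g)\bigr)^{-L}\quad\text{for all }L.\tag{2.2}$$
At an unramified place, it vanishes unless $b_{i+1}\le b_i$ for all $i<j$.

## 3. Set-up

Assume (b) from now on. We first arrange that the odd space is the larger one.

*Case I: $V_0=W\oplus\langle w_1\rangle$.* Put $V=V_0$, $\pi=\pi_0$ and $\Pi=\Pi_0$.

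*Case II: $W=V_0\oplus\langle u_0\rangle$.* Put $V=W\oplus\langle w_1\rangle$ with $(w_1,w_1)=-(u_0,u_0)$, and
$$\pi=\chi\rtimes\pi_0,\qquad\Pi=\Pi_0\boxplus\chi\boxplus\chi^{-1},\qquad\chi=|\cdot|^{i\nu}.$$
We take $\nu\in\mathbb R$ outside a countable set. Then every $\pi_v$ is irreducible, $L(\frac12,\Pi\times\Sigma)\neq0$, and the rank one operators in §6 that depend on $\nu$ are invertible.

Put $G=SO(V)$ and $H=SO(W)$. In both cases $\Pi$ and $\Sigma$ live on $GL_k$, and we regard $\theta$ as an element of $G(F)$ with $\theta w_1=-w_1$.

Add a vector $w_0$ with $(w_0,w_0)=-(w_1,w_1)$, and hyperbolic bases $e_{\pm1},\dots,e_{\pm(k-1)}$ and $e'_{\pm1},\dots,e'_{\pm k}$. The vectors of positive index form chains $\mathbf e,\mathbf e'$ spanning $E,E'$. Those of negative index span $E_-,E'_-$. Put
$$W_1=E\oplus\langle w_0\rangle\oplus V\oplus E_-,\qquad V'=E'\oplus V\oplus E'_-,\qquad W_2=E'\oplus W_1\oplus E'_- .$$
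These have dimensions $3k$, $3k+1$ and $5k$. Call their special orthogonal groups $H_1$, $G'$ and $H_2$.

Set $e_k=w_0$ and $e_{-k}=w_0/(w_0,w_0)$. Define $\xi_0\in\mathfrak{so}(W_1)$ by
$$\xi_0e_i=e_{i+1},\qquad\xi_0e_{-i-1}=-e_{-i}\quad(1\le i<k),\qquad\xi_0e_{-1}=0,\qquad\xi_0V=0.$$
The vectors $x_i=\xi_0^{\,i-1}(w_1+w_0)$, $1\le i\le k$, form a chain $\mathbf x$ spanning $X=\langle w_1+w_0\rangle\oplus E_-$. The stabilizer $P\subset H_1$ of $X$ has Levi subgroup $GL_k\times H$.

Inside $H_1$, let $N=N_{\mathbf x}$ with the character for $z=0$, and let $U=N_{\mathbf e}$ with the character for $z=w_0$. Both characters come from the linear form $a\wedge b\mapsto(\xi_0a,b)$, and we write $\psi$ for both. The group $G$ normalizes $(U,\psi)$, and
$$U=(U\cap N)\,Y,\qquad \mathrm{Lie}\,Y=E\wedge(E+\langle w_1-w_0\rangle+W).$$
The group $Y$ lies in the unipotent radical opposite to $P$.

Fix a finite set $S$ of places containing the archimedean and dyadic places and the exceptional places in (A), outside which all these data are unramified. Write $G_S=G(F_S)$. We identify $\sigma_S$ with the forms in $\sigma$ that are unramified outside $S$, and similarly for other representations. For $\varphi,\varphi'\in\sigma_S+\theta\sigma_S$, for $\phi,\phi'\in\pi_S$, and for $Z=H_S$ or $\theta H_S$, put
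$$\alpha_Z=\int_Z\langle h\varphi',\varphi\rangle\,\overline{\langle h\phi',\phi\rangle}\,dh.\tag{3.1}$$

**Lemma 3.1.** *The integral $\alpha_{H_S}$ is not identically zero for $\varphi,\varphi'\in\sigma_S$. If $\theta\sigma=\sigma$, then $\alpha_{\theta H_S}=\varsigma\,\alpha_{H_S}$.*

*Proof.* In Case I this is (B). In Case II the $H_S$-orbit of the line $\langle u_0+w_1\rangle$ has full measure among isotropic lines, and its stabilizer is $H_{0,S}$. The element $\theta$ fixes this line and acts trivially on the fibre of $\pi_S$ over it. For $\phi,\phi'$ compactly supported in the orbit, Fubini's theorem gives
$$\alpha_{H_S}=\iint_{(H_{0,S}\backslash H_S)^2}\int_{H_{0,S}}\langle hx'\varphi',x\varphi\rangle\,\overline{\langle h\phi'(x'),\phi(x)\rangle}\,dh\,dx\,dx'.$$
Concentrating $\phi,\phi'$ near the base point gives the first claim. Applying $\theta$ to $(\varphi',\phi')$ gives the second. ∎

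Under the hypothesis of Theorem 2 we can therefore fix $\varphi'\in\sigma_S$, $\varphi\in\sigma_S+\theta\sigma_S$ and $K$-finite $\phi,\phi'$ with
$$\alpha_{H_S}+\alpha_{\theta H_S}\neq0.\tag{3.2}$$
If $\theta\sigma\ne\sigma$, take $\varphi$ orthogonal to $\theta\sigma$. Its projection to $\sigma_S$ can still be prescribed.

## 4. A regularized integral

Let $\mathcal T$ be the space of smooth functions $\mathcal W$ on $H_{1,S}$, of uniform moderate growth, with $\mathcal W(ng)=\psi(n)\mathcal W(g)$ for $n\in N_S$. A sequence in $\mathcal T$ *converges boundedly* if its members have a common level and common growth bounds, and all right derivatives converge pointwise.

**Lemma 4.1.** *There is a $(U_S,\psi)$-equivariant linear form $A$ on $\mathcal T$, continuous for bounded convergence, such that*
$$A(\mathcal W)=\int_{Y_S}\mathcal W(y)\psi(y)^{-1}dy$$
*whenever the integral converges absolutely.*

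*Proof.* First define $A$ by the integral for $\mathcal W$ compactly supported modulo $N_S$. We claim that for each level and each $C$ there is a finite formula
$$A(\mathcal W)=\sum_i\int_{Y_S}c_i(y)(D_i\mathcal W)(y)\,dy,\qquad|c_i(y)|\ll b_1(y)^{-C},\tag{4.1}$$
where the $D_i$ are right convolutions by compactly supported distributions.

The claim implies the lemma. On $Y_S$ the norm $\|y\|$ is bounded by a power of $b_1\cdots b_k$. So by (2.2), for $C$ large, (4.1) converges for all $\mathcal W$ of a given level and growth. Each $\mathcal W\in\mathcal T$ is a bounded limit of its products with cut-off functions, and dominated convergence gives all the assertions. We prove (4.1) one place at a time.

*Finite places.* Let $\mathcal Z$ be the closed set of isotropic $k$-planes $X'$ with $X'\cap E\neq0$. For such $X'$, the character $\psi$ is nontrivial on the intersection of $U$ with the unipotent radical of the stabilizer of $X'$. Otherwise, taking annihilators in the Lie algebra, some $\xi\in\xi_0+\mathfrak u^\perp$ would preserve $X'$. Such a $\xi$ satisfies
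$$\xi e_i\in e_{i+1}+\langle e_1,\dots,e_i\rangle\qquad(1\le i<k).\tag{4.2}$$
Then $X'$ would contain a vector of $w_0+E$, which is anisotropic.

By the localization principle [BZ, §6], the sections over $\mathcal Z$ of any representation parabolically induced from $P$ have zero $(U,\psi)$-coinvariants. Regard the family of all $\mathcal W$ of a given level as one vector-valued section. We obtain a compact open subgroup $U_c\subset U$ such that all the averages $\int_{U_c}\psi(u)^{-1}\mathcal W(\cdot\,u)\,du$ vanish over a common neighbourhood of $\mathcal Z$.

Averaging does not change $A$. Since $y^{-1}x_1\in x_1+E$, the plane $y^{-1}X$ approaches $\mathcal Z$ as $b_1(y)\to\infty$. This proves (4.1).

*Archimedean places.* We treat a real place. At a complex place, apply the same argument to the holomorphic and antiholomorphic variables.

Let $\mathfrak h$ be the complexified Lie algebra of $H_1$. Put $z(g)=g^{-1}x_1$ and $z_a=(z,a)$ for $a\in W_1$. Right derivatives and multiplications by the $z_a$ give an action of $\mathcal R=\mathcal U(\mathfrak h\ltimes W_{1,\mathbb C})$. We show that the right module $\mathcal M=A\circ\mathcal R$ is finitely generated over $\mathcal U(\mathfrak h)$.

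Give $e_{\pm i}$ the weight $\pm(k-i)$, and give $V$ weight $0$. Then $\mathfrak u$ is the part of $\mathfrak h$ of positive weight. Use the Kazhdan filtration on $\mathcal R$: an element of $\mathfrak h$ of weight $j$ has degree $1-j$, and $z_a$ has degree $-j$ if $a$ has weight $j$. The graded algebra is commutative.

The algebra $\mathfrak u$ acts on $A$ by $d\psi$, and $z_a$ acts by $(x_1,a)$ for $a\in E^\perp$. By Poincaré–Birkhoff–Witt, the filtration on $\mathcal M$ is therefore nonnegative. Moreover $\mathrm{gr}\,\mathcal M$ is a quotient of the positively graded polynomial ring in
$$(\xi,z)\in(c\,\xi_0+\mathfrak u^\perp)\times(x_1+E),$$
where $c\neq0$ depends on $\psi$.

Let $Z_i,Z_i^*$ be dual bases of $\mathfrak h$. On $W_1$-valued functions put $\mathbb E\Phi=\sum_i Z_i^*R(Z_i)\Phi$, where $R$ is right differentiation. This operator preserves the space of sums of functions $\phi(g)g^{-1}x$, with $x\in X$ and $\phi$ left invariant under the unipotent radical of $P$. Indeed, $\sum Z_i^*Z_i$ is scalar on $W_1$, and $\sum (R(Z_i)\phi)(g)Z_i^*$ lies in $\mathrm{Ad}(g^{-1})\mathfrak p$.

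As $X$ is isotropic, $(z,\mathbb E^{2m}(\mathcal Wz))=0$ for all $m$. So the symbols $(\xi^mz,\xi^mz)$ annihilate $\mathrm{gr}\,\mathcal M$. At $\xi=c\xi_0$ their only common zero is $z=x_1$. To see this, write $z=x_1+\sum t_ie_i$ and let $i$ be minimal with $t_i\neq0$. Then $\xi_0^{k-i}z\in t_iw_0+E_-$ is anisotropic. By the graded Nakayama lemma,
$$\mathcal M=\sum_iA\circ p_i\circ\mathcal U(\mathfrak h)$$
for finitely many polynomials $p_i(z)$.

For any $L$, write $A\circ\|z\|^{2L}=\sum_i A\circ p_i\circ u_i$ with $u_i\in\mathcal U(\mathfrak h)$, and apply this to $\|z\|^{-2L}\mathcal W$. Right derivatives of $\|z\|^{-2L}$ are $O(\|z\|^{-2L})$, and the $p_i$ do not depend on $L$. Since $b_1=\|z\|$, this gives (4.1). ∎

## 5. Local nonvanishing

Let $I_s=\Pi_S^s\rtimes\sigma_S$, induced from $P_S$ to $H_{1,S}$. Let $M(s):I_s\to I_{-s}$ be the standard intertwining operator. It is holomorphic at $\frac12$, and its image $\mathcal E_0$ there is the unique irreducible subrepresentation of $I_{-1/2}$.

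Let $\ell_\Pi$ be a Whittaker functional on $\Pi_S$. With $\varphi$ as in (3.2), define for $f\in I_s$
$$A(f,\varphi)=A\bigl(g\mapsto\langle(\ell_\Pi\otimes1)f(g),\varphi\rangle\bigr),\qquad A^\theta(f)=A(f,\varphi)+A(\theta f,\theta\varphi).$$
By (4.1), these forms are entire on holomorphic sections.

**Proposition 5.1.** *The form $A^\theta$ is nonzero on $\mathcal E_0$.*

We prove this by decomposing $A^\theta\circ M(s)$ spectrally on $G_S$.

The set $PUG$ is open in $H_1$, and $P\cap UG=(U\cap N)H$. Call a section $f_s$ *basic* if it is supported in this set and its restriction to $U_SG_S$ is independent of $s$ and compactly supported modulo $(U\cap N)_SH_S$. For any $\beta'\in C_c^\infty(G_S)$, averaging a test function on $U_SG_S$ gives a basic section with
$$A(gf_s,\varphi)=\int_{H_S}\beta'(hg)\langle h^{-1}\varphi',\varphi\rangle\,dh\qquad(g\in G_S)\tag{5.1}$$
for all $\varphi$.

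Let $\beta\in C_c^\infty(G_S)$ be $K$-finite. The Plancherel formula reads
$$\beta(g)=\sum_{\mathcal O}\int\beta_\lambda(g)\mu(\lambda)\,d\lambda,\qquad\beta_\lambda(g)=\mathrm{tr}\bigl(\pi_\lambda(g^{-1})\pi_\lambda(\beta)\bigr).$$
The sum is over finitely many families $\mathcal O=\{\pi_\lambda\}$. At each place such a family has the form $\tau_1^{i\lambda_1}\times\dots\times\tau_r^{i\lambda_r}\rtimes\delta$, with discrete series $\tau_j,\delta$ and real $\lambda_j$. Put
$$J_\lambda(f)=\int_{G_S}A^\theta(gf)\beta_\lambda(g)\,dg.$$

This converges when $f$ is basic, or when $f\in I_s$ with $\mathrm{Re}\,s\gg0$. It does so even with $\beta_\lambda$ replaced by $\Xi^G(g)\|g\|^c$, where $\Xi^G$ is Harish-Chandra's function and $c>0$ is small. Indeed, the integral over $H_S$ converges with moderate growth by (B). For the remaining integral, note that the $UG$-orbit of the Plücker vector of $X$ is closed: it is cut out by fixing the pairing with $e_1\wedge\dots\wedge e_k$. So large $\mathrm{Re}\,s$ gives arbitrary polynomial decay on $Y\times H\backslash G$.

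Thus $J_\lambda(f)$ is rapidly decreasing for real $\lambda$ and holomorphic for small $\mathrm{Im}\,\lambda$. The next lemma uses the globalization method of [SV, §16.3] and [ILM, Appendix A].

**Lemma 5.2.** *For each $u\notin S$ there is a supercuspidal representation $\pi'_u$ of $G(F_u)$ with the following property. Let $w\notin S\cup\{u\}$ and $T=S\cup\{u,w\}$. Call a complex $\lambda$ global if $\pi_\lambda\otimes\pi'_u$ is a component of a cuspidal representation $\pi'$ with generic parameter whose period against $\sigma$ is nonzero on vectors unramified outside $T$. If $\alpha_{H_S}$ is not identically zero on the family $\mathcal O$, then every real $\lambda$ is a limit of global points.*

*Proof.* Take an irreducible tame symplectic representation of $W_{F_u}$ of dimension $k$, and let $\pi'_u$ be the corresponding generic supercuspidal representation. Its conductor $k$ is even. So its Gross–Prasad characters against the unramified $\Sigma_u$ are trivial, as are those of $\Pi_u$. Since $(\pi_u,\sigma_u)$ is distinguished, so is $(\pi'_u,\sigma_u)$.

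Fix a further place $u'\notin T$. Take a test function $\beta_1$ on $G(F_{S\cup\{u'\}})$, spherical at $u'$, and extend it to $G(\mathbb A)$ as follows:

- at $u$, use a positive definite matrix coefficient of $\pi'_u$;
- at $w$, use the characteristic function of $H(\mathcal O_w)K_n$, where $K_n$ runs through the congruence subgroups;
- elsewhere, use the unit element.

Integrate the automorphic kernel over $[H]^2$ against $\bar\varphi_1\otimes\varphi_1$, with $\varphi_1\in\sigma$ unramified outside $S\cup\{u\}$. The spectral side is a sum of positive distributions attached to cuspidal representations with nonzero period.

As $n\to\infty$, the terms with $\gamma\notin H(F)$ disappear by dominated convergence. For suitable vectors at $u$, the limit is a positive multiple of $\int_H\beta_1(h)\langle h\varphi_1,\varphi_1\rangle\,dh$. By the Plancherel formula and (B), for suitable $\varphi_1$ the support of this distribution contains $\pi_\lambda\otimes\pi_{u'}$ for $\lambda$ in general position. Hence that representation is a Fell limit of components of cuspidal representations $\pi'_n$ with nonzero period.

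The Satake parameters of $\pi'_n$ at $u'$ tend to unitary ones. So for large $n$ the parameter of $\pi'_n$ is generic. By (A) and [MS], $\pi'_{n,S}$ is a constituent of a representation induced from a discrete series twisted by exponents with real parts at most $\frac12-\frac1{k^2+1}$ in absolute value.

These representations contain a fixed $K$-type, and their infinitesimal characters converge. Along a subsequence the discrete series is therefore fixed and the exponents converge. The representation $\pi_\lambda$ is a constituent of the limit. By (A), the real parts of the limiting exponents lie in $\frac12\mathbb Z$, so they vanish. The limiting datum is then conjugate to that of $\pi_\lambda$. Irreducibility is an open condition, so $\pi'_{n,S}=\pi_{\lambda_n}$ with $\lambda_n\to\lambda$. ∎

With $\gamma=\prod_{v\in S}\gamma_v$, put
$$\Gamma(s,\lambda)=\frac{\gamma(s+\frac12,\Pi\times\pi_\lambda,\psi)}{\gamma(s,\Pi\times\Sigma,\psi)\,\gamma(2s,\Pi,\wedge^2,\psi)}.$$

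**Lemma 5.3.** *Let $f_s$ be basic, so that $J(\lambda)=J_\lambda(f_s)$ does not depend on $s$. For each $\mathcal O$ there is a constant $a_{\mathcal O}\neq0$ such that*
$$J_\lambda(M(s)f_s)=a_{\mathcal O}\,\Gamma(s,\lambda)J(\lambda)\qquad(\mathrm{Re}\,s\ll0).$$

*Proof.* If $\alpha_{H_S}$ vanishes on $\mathcal O$, both sides vanish. Otherwise let $\lambda$ be a global point near the real locus, with associated $\pi'$. Let $\mathrm{Eis}(f)$ be the Eisenstein series on $H_1$ induced from $\Pi^s\otimes\sigma$. For data unramified outside $T$ and $\mathrm{Re}\,s\gg0$, (C) gives
$$\int_{[G]}\mathrm{Eis}(f)^{\mathbf e;w_0}(g)\,\overline{\phi_1(g)}\,dg=\frac{L^T(s+\frac12,\Pi\times\pi')}{L^T(s+1,\Pi\times\Sigma)\,L^T(2s+1,\Pi,\wedge^2)}\,Z_T(f,\phi_1),\tag{5.2}$$
where $\phi_1\in\pi'$ and
$$Z_T(f,\phi_1)=\int_{H_T\backslash G_T}\int_{Y_T}\mathcal P\bigl((\ell_\Pi\otimes1)f(yg),\,g\phi_1\bigr)\psi(y)^{-1}dy\,dg .$$
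By local uniqueness, $Z_T=Z_SZ_uZ_w$, and $J_\lambda$ is a linear combination of the forms $Z_S$.

Choose basic sections at $u$ and $w$ with nonzero zeta integrals. Then (5.2) continues $Z_S$ meromorphically. The functional equations of the Eisenstein series and of the $L$-functions give, for every section $f$ at $S$,
$$e_u(s)e_w(s)\,J_\lambda(M(s)f)=\Gamma(s,\lambda)J_\lambda(f).\tag{5.3}$$
Here $e_v$ is the quotient $Z_v(M(s)f_v)/Z_v(f_v)$ divided by the local analogue of $\Gamma$. It is not identically zero and has period $2\pi i/\log q_v$. The function $e_u$ does not depend on $\pi'$.

If $J\equiv0$, the lemma follows by density. Otherwise put
$$e(s,\lambda)=\frac{J_\lambda(M(s)f_s)}{\Gamma(s,\lambda)J(\lambda)}.$$
The product $e(s,\lambda)e_u(s)$ has period $2\pi i/\log q_w$ at global points, and hence for all $\lambda$ by Lemma 5.2. Two places $w$ of different residue characteristics give incommensurable periods, so this product is constant in $s$. Thus $e(s,\lambda)$ has period $2\pi i/\log q_u$. Varying $u$ shows that $e(s,\lambda)=a(\lambda)$ is independent of $s$.

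At a global point with $J(\lambda)\ne0$, apply (5.3) twice. The scalar $M(-s)M(s)$ equals $a(\lambda)^2\Gamma(s,\lambda)\Gamma(-s,\lambda)$. Both this scalar and $\Gamma(s,\lambda)\Gamma(-s,\lambda)$ are nonzero meromorphic functions of $s$ alone. By density, $a(\lambda)^2$ is a nonzero constant, and therefore so is $a(\lambda)$. ∎

**Lemma 5.4.** *For continuous rapidly decreasing $J$,*
$$\lim_{\varepsilon\to0^+}\int\Gamma(\tfrac12-\varepsilon,\lambda)J(\lambda)\mu(\lambda)\,d\lambda=\sum_\lambda c(\lambda)J(\lambda).$$
*The sum is over the finitely many $\lambda$ for which $\pi_\lambda$ has parameter $\Pi_S$, and each $c(\lambda)$ is nonzero.*

*Proof.* We work at one place. The measures will have bounded mass after division by a polynomial, so the result passes to products.

Write $\Pi_v=\bigoplus a_\rho\rho$ with $\rho$ irreducible. A variable $\lambda_j$ gives a singular factor only near the finitely many values at which $\tau_j^{i\lambda_j}$ is a summand of $\Pi_v$. Cut the range of each variable into small intervals around these values and a remainder, and fix one of the resulting boxes. Centre the small intervals at $0$. Change signs so that only one member of each pair $\rho\not\simeq\rho^\vee$ occurs among the corresponding $\tau_j$.

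Let $b_\rho$ be the multiplicity of $\rho$ in the parameter of $\pi_\lambda$ when the centred variables vanish. For each $\rho$, taken up to duality, put $a=a_\rho$ and $b=b_\rho$, and define $\mathbb M\subset\mathbb Z_{\ge0}$ and $c$ by this table.

| type of $\rho$ | $\mathbb M$ | $c$ |
|---|---|---|
| symplectic, $b$ even | even integers | $a(a+1)/2$ |
| symplectic, $b$ odd | odd integers | $a(a-1)/2$ |
| orthogonal ($a,b$ are even) | odd integers | $a(a-1)/2$ |
| not self-dual | all integers | $a^2$ |

In every case $c=\sum_{m\in\mathbb M,\,m<a}(2a-2m-1)$. With $j$ running over the variables attached to $\rho$, put
$$k_\rho=\varepsilon^{c}\,\det\bigl(\lambda_j^m\bigr)_{j;\ m\in\mathbb M,\,m<b}^{2}\ \prod_j(\varepsilon^2+\lambda_j^2)^{-a}.$$

On the box, $\Gamma(\frac12-\varepsilon,\lambda)\mu(\lambda)$ is $\prod_\rho k_\rho$ times a function of polynomial growth, uniformly for small $\varepsilon$. The factors arise as follows.

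- The determinant is the product of the positive roots of the centralizer $O_b$, $Sp_b$ or $GL_b$. Its square accounts for the zeros of $\mu$.
- The last product comes from $L(\varepsilon,\Pi\times\pi_\lambda)$.
- The power of $\varepsilon$ comes from $L(2\varepsilon,\Pi,\wedge^2)^{-1}$, together with $\varepsilon^{-a}$ when $\rho$ occurs in the parameter of $\delta$.

The archimedean growth bounds follow from Stirling's formula, as in [BP, §2.12].

The integral $\int_{-1}^1t^{2m}(\varepsilon^2+t^2)^{-a}dt$ is $O(\varepsilon^{2m+1-2a})$ for $m<a$ and $O(1)$ for $m\ge a$. Expanding the determinant gives
$$\int k_\rho\ll\varepsilon^{\kappa_\rho},\qquad\kappa_\rho=\sum_{m\in\mathbb M,\ b\le m<a}(2a-2m-1).$$
We have $\kappa_\rho\ge0$, with strict inequality if $b<a$. So a box contributes to the limit only if $b_\rho\ge a_\rho$ for all $\rho$. By dimension, the parameter at its centre is then $\Pi_v$.

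In that case the substitution $\lambda=\varepsilon t$ shows that $\prod k_\rho$ tends to a positive multiple of the Dirac mass. The remaining factor is continuous and nonzero at $\varepsilon=0$, $\lambda=0$. ∎

*Proof of Proposition 5.1.* By Lemma 5.3, for $\mathrm{Re}\,s\ll0$,
$$\int_{G_S}A^\theta(gM(s)f_s)\beta(g)\,dg=\sum_{\mathcal O}a_{\mathcal O}\int\Gamma(s,\lambda)J(\lambda)\mu(\lambda)\,d\lambda .$$
The left side is meromorphic on $\mathbb C$ and holomorphic at $\frac12$. For $\mathrm{Re}\,s<\frac12$ the numerator of $\Gamma$ is holomorphic, with polynomial growth in $\lambda$. So the identity persists in that half-plane, and Lemma 5.4 evaluates the left side at $\frac12$.

Choose $\beta$ to kill the members of the packet of $\Pi_S$ other than $\pi_S$, and to satisfy $\mathrm{tr}(\pi_S(g^{-1})\pi_S(\beta))=\overline{\langle g\phi',\phi\rangle}$. Only the points $\lambda$ with $\pi_S\subset\pi_\lambda$ contribute. They are conjugate, so they contribute equally. The value at $\frac12$ is thus a nonzero multiple of
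$$\int_{G_S} A^\theta(gf_s)\,\overline{\langle g\phi',\phi\rangle}\,dg.$$
Take $f_s$ as in (5.1). As $\beta'$ tends to the Dirac mass, this integral tends to (3.2). So it is nonzero for some $\beta'$, and $A^\theta$ is nonzero on some $gM(\frac12)f_{1/2}\in\mathcal E_0$. ∎

## 6. The residual representation

Put $\tau=\Pi_S^{-1/2}\times\Sigma_S^{-1}$. It is irreducible by (E). Let $\ell_\tau$ be its Whittaker functional. We induce from the stabilizer of $E'\oplus X$ in $H_2$, with Levi subgroup $GL_{2k}\times H$.

**Proposition 6.1.** *There is an irreducible space $\mathcal E$ of automorphic forms on $H_2$ with the following properties.*

1. *Its local components are the Langlands quotients of $\Sigma_v^1\times\Pi_v^{1/2}\rtimes\sigma_v$.*
2. *Its constant terms along stabilizers of isotropic spaces of dimension greater than $2k$ vanish.*
3. *There is an embedding $\jmath:\mathcal E_S\to\tau\rtimes\sigma_S$ such that, for $f\in\mathcal E_S$ and $g\in H_{2,S}$, the function $\mathcal W_f(g):h\mapsto f^{\mathbf e',\mathbf x;0}(hg)$ on $[H]$ equals $(\ell_\tau\otimes1)(\jmath f)(g)$.*

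*Proof.* List the summands of $\Sigma$ and then those of $\Pi$ as $\tau_1,\dots,\tau_r$. Form the Eisenstein series induced from $\tau_1^{s_1}\otimes\dots\otimes\tau_r^{s_r}\otimes\sigma$. Let $\mathbf s^0$ have coordinate $1$ at the summands of $\Sigma$ and $\frac12$ at those of $\Pi$.

Factor the intertwining operators into rank one operators. Those whose parameter vanishes at $\mathbf s^0$ are holomorphic and unitary there. For the others, the local integrals converge by temperedness, so any pole comes from
$$L^S(s_a,\tau_a\times\Sigma)L^S(2s_a,\tau_a,\wedge^2),\qquad L^S(s_a+s_b,\tau_a\times\tau_b),\qquad L^S(s_a-s_b,\tau_a\times\tau_b^\vee).$$
The polar hyperplanes through $\mathbf s^0$ are therefore simple. They are $s_a=s_a^0$ for self-dual $\tau_a$ and, in Case II, $s_a+s_b=1$ for the pair $\chi,\chi^{-1}$. Multiply the Eisenstein series by their equations and evaluate at $\mathbf s^0$. This defines $\mathcal E$. Property 2 holds because $\sigma$ is cuspidal.

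A Weyl element contributes to the constant terms only if it inverts all the polar roots. One such element is $w^*$, the shortest one that changes the sign of every $s_a$. Its residue is nonzero, because $L(\frac12,\Pi\times\Sigma)\ne0$ and Rankin–Selberg $L$-functions do not vanish on $\mathrm{Re}\,s\ge1$.

For any contributing $w$, the rank one operators leading from $w$ to the long element are invertible at $\mathbf s^0$. Indeed, each either depends on $\nu$, or has parameter $s_a-s_b\in\{0,\frac12\}$. In the latter case we use unitarity, or (E) and the nonzero central value. So all nonzero constant terms have the same kernel as the long intertwining operator. This proves irreducibility and property 1.

Before taking residues, $\mathcal W_f$ is a sum over sets of sign changes. Each term is the Whittaker coefficient of an Eisenstein series on $GL_{2k}$ at a dominant point. Such a coefficient is an entire Jacquet integral divided by Rankin–Selberg values on $\mathrm{Re}\,s\geq1$, so it introduces no new pole. Among these terms only the one for $w^*$ has all the poles. Its denominators are finite, since the $\tau_a$ are distinct. This proves property 3. ∎

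For $f\in\mathcal E_S$, let $Df$ be the restriction to $G'(\mathbb A)$ of the Bessel coefficient $f^{\mathbf e;w_0}$, which has depth $k-1$.

**Lemma 6.2.** *All Bessel coefficients of $\mathcal E$ of depth at least $k$ vanish. At each $v\notin S$, the function $Df$ is a Hecke eigenfunction with the Satake parameter of $\Pi\boxplus\Sigma[2]$.*

*Proof.* Work at $v\notin S$. Write $D_j$ for the twisted Jacquet functor of depth $j$, with any anisotropic end vector. It is exact, and $D_0$ is restriction.

Consider a representation $(\omega\circ\det_a)\rtimes\rho$ of an even special orthogonal group, where $\omega$ is a character and $a\ge2$. View it as sections over isotropic $a$-planes $X'$. Let $j\geq1$, denote the chain by $e_1,\dots,e_j$ and the end vector by $e_{j+1}$, and let $T'$ be the odd space to which we descend.

A plane $X'$ contributes only if $\psi$ is trivial on those elements of $N_{\mathbf e}$ that preserve $X'$ and act trivially on $X'^\perp/X'$. Taking annihilators, some $\xi$ satisfying (4.2) for $i\le j$ then acts on $X'$ by a scalar. So $X'$ meets $\langle e_1,\dots,e_j\rangle$ trivially, and $X'\cap e_1^\perp$ is orthogonal to $e_1,\dots,e_{j+1}$.

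This leaves at most two orbits of $N_{\mathbf e}SO(T')$. They are represented by $X'\subset T'$ and by $X'=\langle e_{-1}\rangle\oplus X''$ with $X''\subset T'$. Their contributions are
$$(\omega\circ\det\nolimits_a)^{1/2}\rtimes D_j\rho\qquad\text{and}\qquad(\omega\circ\det\nolimits_{a-1})\rtimes D_{j-1}\rho;\tag{6.1}$$
compare [GRS, Theorem 5.1].

Comparing Satake parameters shows that $\mathcal E_v$ is a constituent of a representation induced from $k/2$ characters of $GL_2$, $k/2-1$ characters of $GL_3$, and a representation $\rho_0$ of a group $SO_6$. There are two cases.

If $W_v$ is split, take $\rho_0=(\omega\circ\det_3)\rtimes1$. Both orbits above are empty, so $D_j\rho_0=0$ for $j\ge1$. Since $SO_5$ is transitive on each family of Lagrangians, $D_0\rho_0=(\omega\circ\det_2)\rtimes1$.

If $W_v$ has discriminant character $\eta\ne1$, take for $\rho_0$ the $SL_2$-coinvariants of the Weil representation of $SL_2\times O_6$. Its spherical constituent has parameter $1[3]\boxplus\eta[3]$. In the mixed model, the coinvariants of the Weil representation for a chain of length one and an end vector $z\neq0$ are compactly induced from the character $\psi_{(z,z)}$ of the unipotent subgroup of $SL_2$. The stabilizer of $z$ acts trivially on them. Hence $D_j\rho_0=0$ for $j\ge1$.

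The restriction of this $\rho_0$ to $SO_5$ is the theta lift of the dual of a one-variable Weil representation. By Howe's description of spherical vectors [MVW, Ch. 5], its spherical space has dimension at most one, with parameter $1[2]\boxplus\eta[2]$.

Now apply (6.1) $k-1$ times. We get $D_j\mathcal E_v=0$ for $j\ge k$. We also find that the spherical space of $D_{k-1}\mathcal E_v$ has dimension at most one, with the stated parameter. ∎

## 7. The second descent

For an automorphic function $\Phi$ on $G'$, define the Bessel period
$$\mathcal B(\Phi)=\int_{[H]}\Phi^{\mathbf e';w_1}(h)\overline{\varphi(h)}\,dh.$$
Let $P'\subset G'$ be the stabilizer of $E'$. It has Levi subgroup $GL_k\times G$. Let $a_t$ be the scalar $t$ in $GL_k$, and let $t\in F_S^\times$ run through a sequence tending to $0$ at every place of $S$.

**Proposition 7.1.** *For suitable scalars $c(t)$, the limit*
$$\Lambda(f)=\lim_{t\to0}c(t)\,\mathcal B(a_tDf)$$
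*exists and is a nonzero continuous form on $\mathcal E_S$. It is invariant under the unipotent radical of $P'_S$. It vanishes on $\mathfrak a\,\mathcal E_S$, where $\mathfrak a$ is the annihilator of $\Sigma_S^{-1/2}\delta_{P'}^{1/2}$ in the Hecke algebra of $GL_k(F_S)$.*

*Proof.* **Step 1: exchange of roots.** Let $a$ be one of the $e_i,e'_i$ with $1\le i<k$. Let $b$ be one of the $e_j,e'_j$ with $1\le j\le k$, and let $b^*$ be its dual vector. The elements $a\wedge b^*$ commute like matrix units modulo
$$\mathfrak j=(E+E')\wedge(E+E'+V).$$
For real $d$, give $e_i$ the position $i+d$ and $e'_j$ the position $j$. Let $R_d$ be the unipotent group generated by $\mathfrak j$ and by the $a\wedge b^*$ with $\mathrm{pos}(b)-\mathrm{pos}(a)\ge1$.

Consider the linear form equal to $1$ on each $e_i\wedge e_{-i-1}$ and $e'_j\wedge e'_{-j-1}$, equal to $(w_1,x)$ on $e'_k\wedge x$ for $x\in V$, and zero on the other generators. It defines a character of $R_d$. Let $\mathcal F_d(f)$ be the corresponding Fourier coefficient, paired with $\varphi$ over $[H]$. Then $\mathcal F_{1-k}(f)=\mathcal B(Df)$.

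For integers $1-k\le d<k-1$ we have $R_d=R_{d+1/2}Y_d$ and $R_{d+1}=R_{d+1/2}C_d$. Here $Y_d$ and $C_d$ are the vector groups spanned by
$$e_i\wedge e'_{-i-d-1}\qquad\text{and}\qquad e'_{i'+d}\wedge e_{-i'}$$
respectively. The commutator pairing between them has matrix $\delta_{i+1,i'}-\delta_{i,i'}$.

For $d\ge0$, both indices run from $1$ to $k-1-d$. For $d<0$, we have $-d\le i\le k-1$ and $1-d\le i'\le k$. In both cases the matrix is square and triangular with diagonal entries $\pm1$. The root exchange lemma [GRS, Lemma 7.1] gives
$$\mathcal F_d(f)=\int_{Y_{d,S}}\mathcal F_{d+1}(yf)\,dy,\qquad\mathcal F_{d+1}\bigl(y(\zeta*f)\bigr)=\hat\zeta(y)\,\mathcal F_{d+1}(yf)\tag{7.1}$$
for $\zeta\in C_c^\infty(C_{d,S})$. The places outside $S$ contribute $1$, because the pairing is unimodular.

**Step 2: the last coefficient.** We have $R_{k-1}=N^-\rtimes U$. Here $N^-$ is obtained from $N_{\mathbf e'}\subset H_2$ by omitting the $e'_k\wedge e_{-i}$ with $1\le i\le k$. Expanding along these $k$ coordinates, the coefficient along $R_{k-1}$ becomes
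$$\int_{[U]}\ \sum_{z\in w_1+\langle w_0\rangle+E}f^{\mathbf e';z}(ug)\,\psi(u)^{-1}du .$$
By Lemma 6.2, only isotropic $z$ contribute. They form two $U(F)$-orbits, $w_1\pm w_0+E$. The element $\theta'=a_{-1}\theta$ interchanges the two contributions, so consider the orbit of $x_1=w_1+w_0$.

Let $U^j\subset U$ be the stabilizer of the flag of $(x_1,\dots,x_j)$. We claim that for $1\le j\le k$ this contribution equals the iterated integral
$$\int_{U^j(F)\backslash U(\mathbb A)}f^{\mathbf e',x_1,\dots,x_{j-1};x_j}(ug)\,\psi(u)^{-1}du.$$
For $j=1$ this is unfolding. To pass from $j$ to $j+1$, put $i=k-j$ and expand by (2.1). Integration over the subgroup $\exp(x_j\wedge\langle e_1,\dots,e_i\rangle)$ of $U^j$ forces
$$z'\in x_{j+1}+W+\langle e_1,\dots,e_i\rangle .$$
Again only isotropic $z'$ contribute. Since $x_{j+1}$ is a multiple of $e_{-i}$, the rational points of $\exp(e_i\wedge(W+\langle e_1,\dots,e_{i-1}\rangle))$ act simply transitively on them. Unfolding proves the claim.

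We have $U^k=U\cap N$. A final expansion gives a sum over $z\in W$ of the coefficients $f^{\mathbf e',\mathbf x;z}$. The terms with $z\neq0$ vanish. Indeed, repeated use of (2.1) reduces them to Bessel coefficients of depth at least $2k$ and to the constant terms in Proposition 6.1(2).

We are left with an integral of $\mathcal W_f$ over $Y(\mathbb A)$. Elements of $Y$ fix $E'$, so $b_1=\dots=b_k=1$ for the chain $(\mathbf e',\mathbf x)$. By (2.2) the integrand is rapidly decreasing, and outside $S$ it is supported on integral points. Thus
$$\mathcal F_{k-1}(f)=\int_{Y_S}\bigl(\langle\mathcal W_f(y),\varphi\rangle+\langle\mathcal W_f(y\theta'),\theta\varphi\rangle\bigr)\psi(y)^{-1}dy.\tag{7.2}$$

**Step 3: the limit.** The functional $\ell_\tau$ is the Jacquet integral
$$\ell_\tau(\xi)=\int_{M_k(F_S)}(\ell_\Pi\otimes\ell_\Sigma)\,\xi\left(\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}1&Z\\0&1\end{pmatrix}\right)\psi(-Z_{k1})\,dZ .$$
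It converges absolutely, with a majorant of moderate growth under translation. This follows from the Gindikin–Karpelevich formula, since $-\frac12>-1$ and tempered Whittaker functions are $O(\delta_B^{1/2}(a)\prod|a_i/a_{i+1}|^{-c})$ for every $c>0$.

Translating by $a_t$ multiplies the integral by a scalar and replaces $\psi(-Z_{k1})$ by $\psi(-tZ_{k1})$. Without the character, the integral is the intertwining operator $\tau\to\Sigma_S^{-1}\times\Pi_S^{-1/2}$, which is an isomorphism. It turns $\jmath$ into an embedding
$$\iota:\mathcal E_S\to\Sigma_S^{-1}\rtimes I_{-1/2}.$$
The target has a unique irreducible subrepresentation, so $\iota$ lands in $\Sigma_S^{-1}\rtimes\mathcal E_0$. The map $f\mapsto f_0=(\ell_\Sigma\otimes1)(\iota f)(1)$ is therefore a nonzero $H_{1,S}$-map to $\mathcal E_0$, and it has dense image.

After division by the scalar, the functions $g\mapsto\langle\mathcal W_f(a_tg),\varphi\rangle$ on $H_{1,S}$ converge boundedly to $\langle(\ell_\Pi\otimes1)f_0(g),\varphi\rangle$. The central character of $\Sigma_S$ is trivial at $-1$. So (7.2) and Lemma 4.1 show that the normalized values $\mathcal F_{k-1}(a_tf)$ converge to
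$$\mathcal L_{k-1}(f)=A^\theta(f_0).$$
This form is nonzero by Proposition 5.1.

Conjugation by $a_t$ preserves the pairing between $Y_d$ and $C_d$. Write $f$ as a finite sum of vectors $\zeta*f'$, by Dixmier–Malliavin. Then (7.1), uniform boundedness and dominated convergence apply. By descending induction on $d$, the normalized values $\mathcal F_d(a_tf)$ have continuous limits $\mathcal L_d(f)$ that satisfy (7.1). In particular
$$\mathcal L_d(\zeta*f)=\int\hat\zeta(y)\mathcal L_{d+1}(yf)\,dy,$$
so each $\mathcal L_d$ is nonzero. Put $\Lambda=\mathcal L_{1-k}$.

**Step 4: equivariance.** For $u$ in the unipotent radical of $P'_S$, we have $\mathcal B(a_tu\Phi)=\psi(a_tua_t^{-1})\mathcal B(a_t\Phi)$, and $a_tua_t^{-1}\to1$. This gives the invariance.

The $Y_d$ together make up $Y'=\mathrm{Hom}(E',E)$. The function $y\mapsto\mathcal L_{k-1}(myf)$ is rapidly decreasing on $Y'_S$, locally uniformly in $m\in GL_k(F_S)$. Indeed, let $r_1,\dots,r_{k-1}$ be the last Iwasawa coordinates of $y$ in $GL(E'\oplus E)$. The form $\mathcal L_{k-1}$ is $(U,\psi)$-equivariant and invariant under the unipotent radical attached to $E'$. This gives rapid decay in each $r_i/r_{i+1}$ and in $r_{k-1}$, while $\|y\|\ll|r_1\cdots r_{k-1}|$. Hence
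$$\Lambda(mf)=|\det m|^{1-k}\int_{Y'_S}\mathcal L_{k-1}(myf)\,dy.$$
As a function of $m$, the integrand is a Whittaker function of $\Sigma_S^{-1}|\det|^{(4k-1)/2}$. The total exponent is $k-\frac12$, and $\delta_{P'}^{1/2}=|\det|^k$. This proves the last assertion. ∎

## 8. Proof of Theorem 2

For a set $J$ of indices, put $\Sigma_J=\boxplus_{j\in J}\Sigma_j$. A cuspidal support for $G'$ has *type $J$* if it is
$$\bigotimes_{i\notin J}\Sigma_i^{1/2}\otimes\rho\ \ \text{(Case I)},\qquad\bigotimes_{i\notin J}\Sigma_i^{1/2}\otimes\chi\otimes\rho\ \ \text{(Case II)},$$
where $\rho$ is cuspidal with parameter $\Pi_0\boxplus\Sigma_J[2]$. By (A) and the Jacquet–Shalika classification of isobaric representations, these are the only supports with the Satake parameters of $\Pi\boxplus\Sigma[2]$. They all have the same infinitesimal character.

**Lemma 8.1.** *If $f\in\mathcal E_S$ is finite under a maximal compact subgroup of $G'_S$, then $Df$ is an automorphic form.*

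*Proof.* The function $Df$ has uniform moderate growth, so we need only finiteness under the centre of the enveloping algebra. Take a Levi subgroup $M$ and a cuspidal representation $\rho_M$ of $M(\mathbb A)^1$. Project the constant term of $Df$ onto $\rho_M$. This gives a smooth function on $\mathfrak a_M$ with values in a finite-dimensional space.

Hecke operators act on this function by linear combinations of translations. Fix $v\notin S$. The spherical Hecke algebra of $M(F_v)$ is integral over that of $G'(F_v)$. By Lemma 6.2, translations by a lattice in $\mathfrak a_M$ therefore satisfy polynomial equations of bounded degree.

Fourier expansion along this lattice writes the function as a sum of terms $p_\lambda(x)e^{\langle\lambda,x\rangle}$, with polynomials $p_\lambda$ of bounded degree. Each term satisfies all the Hecke equations. So each nonzero term belongs to a support of some type $J$.

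A fixed power of the ideal of the common infinitesimal character thus kills every cuspidal component of $Df$. It then kills $Df$, by [MW2, I.3.4]. ∎

The next argument is in the spirit of Piatetski-Shapiro's cuspidality criterion for Saito–Kurokawa lifts [PS] and of Mœglin's work on residues [Mo].

**Lemma 8.2.** *Let $J\neq\emptyset$. The $S$-component of a representation induced from a support of type $J$, unramified outside $S$, has no irreducible constituent that embeds in a representation $\Sigma_S^{-1/2}\rtimes\kappa$ with $\kappa$ irreducible.*

*Proof.* Suppose $\pi'_S$ is such a constituent, and say $1\in J$. For a local representation $\omega$ of finite length, let $o(\omega)$ be the order of the pole at $s=\frac12$ of the standard operator $\Sigma_{1,v}^s\rtimes\omega\to\Sigma_{1,v}^{-s}\rtimes\omega$. This order does not increase on passing to a subquotient. Let $n_{v,j}$ be the order of the pole of $L(s,\Sigma_{1,v}\times\Sigma_{j,v})$ at $0$.

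On $\Sigma_{1,v}^s\times\Sigma_v^{-1/2}\rtimes\kappa_v$ the operator factors as $M_3M_2M_1$. Here $M_1$ and $M_3$ exchange the two general linear blocks, and $M_2$ changes the sign of $s$.

The value of $M_2M_1f_s$ at a suitable Weyl element is an integral over a closed subgroup of the unipotent radical opposite to the parabolic that defines $\Sigma_{1,v}^s\rtimes\pi'_v$. Choose a section $f_s$ of $\Sigma_{1,v}^s\rtimes\pi'_v$ supported in the big cell, and compactly supported and independent of $s$ on that radical. We can make this value a nonzero constant. So $M_2M_1f_s$ does not vanish at $\frac12$.

By (E), $M_3$ is $L(s-\frac12,\Sigma_{1,v}\times\Sigma_v)$ times an operator that is invertible at $\frac12$. Hence $o(\pi'_v)\ge\sum_jn_{v,j}$.

Factoring the operator on the representation induced from the cuspidal support gives instead $o(\pi'_v)\le o(\rho_v)+\sum_{i\notin J}n_{v,i}$. Therefore
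$$o(\rho_v)\ge\sum_{j\in J}n_{v,j}\qquad(v\in S).$$

The global operator on $\Sigma_1^s\rtimes\rho$ is the tensor product of these local operators, multiplied by
$$\frac{L^S(s,\Sigma_1\times\Pi_0)\;L^S(s-\frac12,\Sigma_1\times\Sigma_J)\;L^S(2s,\Sigma_1,\mathrm{Sym}^2)}{L^S(s+1,\Sigma_1\times\Pi_0)\;L^S(s+\frac32,\Sigma_1\times\Sigma_J)\;L^S(2s+1,\Sigma_1,\mathrm{Sym}^2)}.$$
At $s=\frac12$ the denominator is finite and nonzero. In the numerator:

- the first factor is nonzero, by (b);
- the second has pole order $1-\sum_{v\in S}\sum_{j\in J}n_{v,j}$, because the complete $L$-function has a simple pole at $0$;
- the third has a simple pole.

So the global operator has a pole of order at least two. Since $\rho$ is cuspidal, this contradicts (D). ∎

*End of the proof of Theorem 2.* Suppose $\mathcal P=0$ on $\sigma\times\pi_0$. By uniqueness in local packets (B) and multiplicity one (A), $\mathcal P$ then vanishes on $\sigma\times\rho$ for every cuspidal $\rho$ on $SO(V_0)$ with parameter $\Pi_0$. It also vanishes on $\theta\sigma\times\rho$. By (C), analytic continuation and (D), the form $\mathcal B$ vanishes on all automorphic forms with support of type $\emptyset$.

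The form $\Lambda$ is continuous and nonzero, so $\Lambda(f)\ne0$ for some $f$ as in Lemma 8.1. Let $\mathcal D$ be the Harish-Chandra module for $G'_S$ generated by $Df$. Let $\mathcal D'$ be its projection to the supports of nonempty type. Both have finite length. Since $\Lambda$ is a limit of Bessel periods, it defines a nonzero form on $\mathcal D'$.

By Proposition 7.1, the Jacquet module of $\mathcal D'$ along $P'$ has a nonzero quotient killed by $\mathfrak a$. The normalized Jacquet module therefore has an irreducible quotient $\Sigma_S^{-1/2}\otimes\kappa$. By Frobenius reciprocity, some irreducible constituent of $\mathcal D'$ embeds in $\Sigma_S^{-1/2}\rtimes\kappa$. By (D), it is a constituent of a representation induced from a support of nonempty type. This contradicts Lemma 8.2. ∎

## 9. Proof of Theorem 1

The implication (a)⇒(b) is in (C). For the converse, Theorem 2 leaves only the case $\theta\sigma=\sigma$.

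In that case, extend each $\sigma_v$ to $O(W_v)$, spherically for $v\notin S$, so that $\theta$ acts on the product by conjugation. Evaluation at $1$ is then $O(W)(F)$-invariant, so the extension is automorphic.

*Suppose every $\Sigma_j$ has even dimension.* By the multiplicity formula for $O(W)$ [CZ], the twist of the extension by $\det$ at one place is also automorphic. Its restriction to $SO(W)$ is a space $\sigma'\simeq\sigma$ with the opposite sign $\varsigma$. Theorem 2 applies to one of $\sigma$ and $\sigma'$.

*Suppose $\Sigma_1$ has odd dimension.* We show that $\varsigma=1$. For $v\notin S$ and $\pi'_v$ distinguished with $\sigma_v$, let $\varsigma_v(\pi'_v)$ be the sign of $\theta$ on the invariant form. The Gross–Prasad theorem for full $p$-adic orthogonal groups [AG], whose classification hypotheses are supplied by (A), shows that $\varsigma_v(\pi'_v)\,\epsilon(\frac12,\pi'_v\times\Sigma_{1,v})$ is independent of the tempered $\pi'_v$. For unramified $\pi'_v$ it equals $1$. Hence
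$$\varsigma_v(\pi'_v)=\epsilon(\tfrac12,\pi'_v\times\Sigma_{1,v}).\tag{9.1}$$

Formula (9.1) extends to local components of representations with generic global parameter. Such a component is an irreducible standard module with exponents less than $\frac12$, and the tempered members of its family are also distinguished [MW3]. The integrals of matrix coefficients converge in this range. They form a nonzero holomorphic family of invariant forms with the sign (9.1), and a leading Taylor coefficient gives a form with that sign on $\pi'_v$.

Take a family with $\pi_S\subset\pi_{\lambda_0}$. By Lemmas 3.1 and 5.2, there is a global point $\lambda$ arbitrarily near $\lambda_0$, with associated $\pi'$. By continuity of the integrals (3.1), the sign of $\theta$ for $\pi'_S$ is $\varsigma$. The period of $\pi'$ is $\theta$-invariant, so
$$\varsigma\,\varsigma_u(\pi'_u)\,\varsigma_w(\pi'_w)=1.$$
By (C), $L(\frac12,\pi'\times\Sigma_1)\ne0$, so its global root number is $1$. The root number at $S$ is constant in the family. With (9.1), this gives
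$$\varsigma=\epsilon_S(\tfrac12,\pi_\lambda\times\Sigma_1)=\epsilon(\tfrac12,\Pi\times\Sigma_1)=1,$$
where the last equality follows from (b). Theorem 2 now gives (a).

Finally, take a pair of everywhere tempered discrete parameters with nonzero central value. All the root numbers $\epsilon(\frac12,\Pi_i\times\Sigma_j)$ are $1$. By the local conjecture [W2, CL], the multiplicity formula (A) and [GGP, §26], the locally distinguished members are the components of a discrete automorphic representation of a relevant pair over $F$. This representation is tempered, hence cuspidal, and it satisfies (b). So it has a nonzero period. ∎
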